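# Wave operators on $L^p$ at the critical decay rate, and the fractional Hardy semigroup

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=(-\Delta)^{\alpha/2}+V$ on $\mathbb R^d$, where $1<\alpha<d$ and $|\partial^\beta V(x)|\le C_\beta|x|^{-\alpha-|\beta|}$. No smallness, symmetry or homogeneity is assumed. Under scale-invariant forms of the usual spectral assumptions, we prove that the wave operators are bounded on $L^p$ for $1<p<p_H$ and unbounded for $p>p_H$, and we identify $p_H$. The decay rate $|x|^{-\alpha}$ is optimal. Away from zero energy, decay $|x|^{-1-\varepsilon}$ suffices for all $1<p<\infty$. In particular, for $1<\alpha<2$ the fractional Hardy semigroup is similar on $L^p$ to the free stable semigroup whenever it is bounded on $L^p$, even at the critical coupling.

## 1. Introduction

Throughout, $d\ge2$, $H_0=|D|^\alpha=(-\Delta)^{\alpha/2}$ and $H=H_0+V$. For $\alpha<2$, Bogdan, Jakubowski, Lenczewska and Pietruska-Pałuba [BJLP] studied

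$$V=-\kappa_\delta|x|^{-\alpha},\qquad \kappa_\delta=\frac{2^\alpha\Gamma(\frac{\delta+\alpha}2)\Gamma(\frac{d-\delta}2)}{\Gamma(\frac\delta2)\Gamma(\frac{d-\delta-\alpha}2)},\qquad 0\le\delta\le\frac{d-\alpha}2 .$$

The largest value $\kappa_*=\kappa_{(d-\alpha)/2}$ is the sharp Hardy constant. With $p^*=\max(p,p')$, they proved that $e^{-tH}$ is contractive on $L^p$ if and only if $\delta\le(d-\alpha)/p^*$, and bounded if and only if $\delta<d/p^*$.

The question behind such results is how much of the $L^p$ theory of $H_0$ survives a potential of critical size. The strongest answer is the $L^p$ boundedness of the wave operators $W_\pm=\operatorname{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}$, because the identity

$$F(H)1_{(0,\infty)}(H)=W_\pm F(H_0)W_\pm^* \tag{1.1}$$

then transfers every $L^p\to L^q$ estimate at once.

### Previous results

*Rapidly decaying potentials.* For $\alpha=2$ the theory begins with Yajima [Y1]. The results of [Y2, FY] assume $|V|\lesssim\langle x\rangle^{-d-2-\varepsilon}$ and some regularity. For $d=3$, Beceanu [B] and Beceanu–Schlag [BS] treat rough potentials in classes at or near scale invariance. These classes require summability over dyadic shells and exclude $|x|^{-2}$. Orders $\alpha>2$ are treated in [EG, EGG].

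*Critical potentials.* Miao, Su and Zheng [MSZ] treated $-\Delta+a|x|^{-2}$ with $a$ constant. Fanelli, Su, Wang, Zhang and Zheng [FSWZZ] obtained $L^p$-bounded intertwiners for angle-dependent $a$ when $d=2$, and conjectured a result for zonal $a$ in higher dimensions. Xiong, Yao and Zhang [XYZ] constructed $L^p$-bounded intertwiners for $|D|+a/|x|$ in $\mathbb R^3$ with subcritical coupling. All three use exact homogeneity and separation of variables. The preprint [P], which I have not been able to consult, may overlap with the special case $\alpha=2$, $V$ homogeneous, of the results below.

*The fractional Hardy operator.* Mizutani and Yao [MY] proved Strichartz estimates for $\alpha>1$ and subcritical coupling. Ishida and Merz [IM] proved that the wave operators exist and are complete on $L^2$ in the short-range case $\alpha>1$, and do not exist in the long-range case. Merz [M] proved a Hörmander multiplier theorem in the optimal range of $p$, requiring more than $2d+8$ derivatives when $\alpha>1$.

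### Results

For $1<\mu<d$, let $\mathcal V^\mu$ be the Fréchet space of real $V\in C^\infty(\mathbb R^d\setminus0)$ with

$$|\partial^\beta V(x)|\le C_\beta|x|^{-\mu-|\beta|}\quad\text{for all }\beta .$$

Put $V_\lambda(x)=\lambda^{-\alpha}V(x/\lambda)$ and $H_\lambda=H_0+V_\lambda$ for $\lambda>0$. Operators are defined by closing their quadratic forms on $C_c^\infty(\mathbb R^d)$. Call $V\in\mathcal V^\alpha$ *regular* if the following two conditions hold.

**(R1)** There are $c,C>0$ such that, for all $u\in H^{\alpha/2}$,
$$\langle (H_0+V)u,u\rangle\ge c\|u\|_{H^{\alpha/2}}^2-C\|u\|_2^2,\qquad \|(H_0+V)u\|_{\dot H^{-\alpha/2}}\ge c\|u\|_{\dot H^{\alpha/2}} .$$

**(R2)** If $U$ lies in the closure of $\{V_\lambda\}_{\lambda>0}$ in $C^\infty(\mathbb R^d\setminus0)$, then $(H_0+U)u=u$ has no nonzero solution in $H^{\alpha/2}$.

These are scale-invariant forms of the usual assumptions that zero is a regular point and that there are no positive eigenvalues. Negative eigenvalues are allowed. For $\alpha=2$, (R2) always holds.

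**Theorem 1.** *Let $1<\alpha<d$. Let $V\in\mathcal V^\alpha$ be regular, or let $V=-\kappa_*|x|^{-\alpha}$. Let $p_H$ be the supremum of all $q\in[2,\infty)$ for which the Bernstein inequality*

$$\sup_{\lambda>0}\|1_{(0,1]}(H_\lambda)\|_{2\to q}<\infty \tag{1.2}$$

*holds. Then $W_\pm$ exist and satisfy (1.1). They are bounded on $L^p$ for $1<p<p_H$ and unbounded for $p_H<p<\infty$.*

**Corollary 2.** *Let $1<\alpha<d$ and $V\in\mathcal V^\alpha$.*

*(a) Suppose $H\ge cH_0$ for some $c>0$. Suppose also that $\alpha=2$, or $V$ is homogeneous of degree $-\alpha$, or $x\cdot\nabla V\le0$. Then $V$ is regular and*
$$p_H=\sup\{p:\ \sup_{t>0}\|e^{-tH}\|_{p\to p}<\infty\}\ \ge\ \frac{2d}{d-\alpha}.$$
*If in addition $\alpha\le2$ and $V\ge0$, then $p_H=\infty$.*

*(b) Suppose $|x|^\alpha V(x)\to0$ as $x\to0$ and as $x\to\infty$. Suppose $H$ has no positive eigenvalues and $(H_0+V)u=0$ has no nonzero solution in $\dot H^{\alpha/2}$. Then $W_\pm$ are bounded on $L^p$ for all $1<p<\infty$.*

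*(c) Let $\alpha<2$, $V=-\kappa_\delta|x|^{-\alpha}$ with $0\le\delta\le(d-\alpha)/2$, and $1<p<\infty$. Then $W_\pm$ are bounded on $L^p$ if and only if $p\delta<d$. Whenever $e^{-tH}$ is bounded on $L^p$, the $W_\pm$ are isomorphisms of $L^p$ and*
$$e^{-tH}=W_\pm e^{-tH_0}W_\pm^{-1}.$$

Thus, throughout the boundedness range of [BJLP], the Hardy semigroup is the free contraction semigroup in an equivalent norm.

More generally, under the hypotheses of Theorem 1, for every Borel function $F$,

$$\|F(H)1_{(0,\infty)}(H)\|_{p\to q}\approx\|F(H_0)\|_{p\to q},\qquad p,q\in(p_H',p_H).$$

So Hörmander's multiplier theorem holds for the positive part of $H$ with the Euclidean condition of more than $d/2$ derivatives. The free dispersive estimate also transfers: for $2\le p<p_H$ and $\vartheta=d(\frac12-\frac1p)$,

$$\|H^{-\vartheta(2-\alpha)/\alpha}e^{-itH}1_{(0,\infty)}(H)\|_{p'\to p}\lesssim|t|^{-\vartheta}.$$

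For $\alpha=2$ this covers every smooth subcritical $a(x/|x|)|x|^{-2}$, such as the point dipole, in every dimension $d\ge3$.

Away from zero energy we reach the short-range threshold.

**Theorem 3.** *Let $1<\mu<\min(\alpha,d)$, $V\in\mathcal V^\mu$ and $\lambda_0>0$. Suppose $H$ has no eigenvalue in $[\lambda_0^\alpha,\infty)$; this is automatic for $\alpha=2$. Let $\chi$ be real, smooth, supported in $(\lambda_0,\infty)$ and constant near $\infty$. Then $W_\pm\chi(|D|)$ are bounded on $L^p$ for all $1<p<\infty$.*

This applies to every real $V$ with $|\partial^\beta V|\lesssim_\beta\langle x\rangle^{-1-\varepsilon-|\beta|}$. For the contrasting behaviour of modified wave operators, see Hoshiya–Taira [HT].

The next result shows that the decay in Theorem 1 cannot be weakened even by a logarithm, and that the cutoff in Theorem 3 is needed.

**Proposition 4.** *Let $1<\alpha<d$. Let $V\ge0$ be radial, with $V\lesssim\langle x\rangle^{-1-\varepsilon}$ and $|x|^\alpha V(x)\to\infty$ as $x\to\infty$. Then $W_\pm$ are unbounded on $L^p$ for every $1\le p<2$.*

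We assume smoothness away from the origin and exclude $p=1,\infty$, so our theorems do not contain the earlier results for rough potentials. We make no claim for $\alpha\le1$.

**Method.** Yajima writes the Born terms as superpositions of reflections and translations. We use rotations, dilations and Mikhlin multipliers instead. The key point (Lemma 7) is that $V$, acting between two spheres in Fourier space, is an absolutely convergent superposition of rotations composed with Mikhlin multipliers as soon as $\mu>1$. It also gains angular regularity, so the remainder of the Born series needs only $L^2$ theory. The use of Hölder spaces for the $T$-matrix goes back to Friedrichs and Faddeev.

## 2. Limiting absorption, uniformly in the scale

We treat three cases together.

- **A:** $\mu=\alpha$ and $V$ is regular.
- **B:** $\mu=\alpha$ and $V=-\kappa_*|x|^{-\alpha}$.
- **C:** the setting of Theorem 3.

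In A and B put $I=(0,\infty)$ and $\chi=1$. In C put $I=[\lambda_0,\infty)$. Complex conjugation exchanges $W_+$ and $W_-$, so we only consider $W=W_-\chi(|D|)$.

Let $G=\{g=\lambda O:\lambda>0,\ O\in SO(d)\}$ and $|g|=\lambda$. Put
$$V_g(x)=\lambda^{-\alpha}V(Ox/\lambda),\qquad H_g=H_0+V_g,\qquad R_g(z)=(H_g-z)^{-1}.$$
The substitution $u\mapsto u(g^Tx)$ conjugates $\lambda^\alpha H_g$ to $H$. We write $R(z)$ and $R_0(z)$ for the resolvents of $H$ and $H_0$.

A family indexed by $g$ or $\lambda$, with $\lambda\in I$, is *tame* if it is smooth in $(\log\lambda,O)$ and bounded together with all its derivatives. The family $V_g$ is tame in $\mathcal V^\mu$. In case C it tends to $0$ as $\lambda\to\infty$.

Let $S$ be the unit sphere, $\mathfrak h^m=H^m(S)$ and $\mathfrak h=L^2(S)$. The Fourier transform is unitary. Let $H^{r,m}$ have the norm $\|\langle x\rangle^m\langle D\rangle^ru\|_2$. The embedding $H^{r,m}\subset H^{r',m'}$ is compact if $r>r'$ and $m>m'$.

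Let $\mathcal Z=\{z:|z-1|\le c_0,\ \operatorname{Im}z\ge0\}$, with $c_0$ small. At real points, resolvents denote boundary values from above. We use three standard facts.

**(F1)** For $\sigma>\frac12$, $R_0(z):H^{r,\sigma}\to H^{r+\alpha,-\sigma}$ is norm continuous on $\mathcal Z$.

**(F2)** For $\sigma>\frac12$ and $f\in H^{-\alpha/2,\sigma}$, $\operatorname{Im}\langle R_0(1)f,f\rangle$ is a fixed nonzero multiple of $\|\hat f|_S\|_{\mathfrak h}^2$. If $f\in H^{r,\sigma}$, $\frac12<\sigma\le1$ and $\hat f|_S=0$, then $R_0(1)f\in H^{r+\alpha,\sigma-1}$.

**(F3)** If $s,s'\in(0,d/2)$ and $s+s'=\mu$, multiplication by $U$ maps $H^{s,m}$ to $H^{-s',m+\mu}$ with norm $\lesssim\sup|x|^\mu|U|$.

For frequencies near $S$, (F1) and (F2) reduce to Agmon's results [A] for $-\Delta$ by a smooth multiplier. For the other frequencies they follow from Plancherel's theorem. (F3) follows from Hardy's inequality.

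**Proposition 5.** *There are $s\le s'$ in $(0,d/2)$ with $s+s'=\mu$, and $\sigma\in(\frac12,\frac\mu2]$, such that*
$$R_g(z):H^{-s,\sigma}\to H^{s,-\sigma}$$
*extends norm continuously to $|g|\in I$, $z\in\mathcal Z$. The family $R_g(1)$ is tame, and*

$$R_g=R_0-R_0V_gR_g=R_0-R_gV_gR_0 . \tag{2.1}$$

*Proof in cases A and C.* Take $s=s'=\sigma=\mu/2$ and $X=H^{-\mu/2,\mu/2}$. We claim that, uniformly in $g$,

$$\|f\|_X\lesssim\|f+V_gR_0(1)f\|_X . \tag{2.2}$$

Otherwise there are $U_n=V_{g_n}$ and unit vectors $f_n$ with $f_n+U_nR_0(1)f_n\to0$ in $X$. Passing to a subsequence, $f_n\rightharpoonup f$ and $U_n\to U$ in $C^\infty(\mathbb R^d\setminus0)$. Dominated convergence gives $U_n\phi\to U\phi$ in $X$ for test functions $\phi$. Hence $f=-Uu$, where $u=R_0(1)f$.

Since $\langle u,Uu\rangle$ is real, $\hat f|_S=0$. By (F2) and (F3), the weight of $f$ improves repeatedly by $\mu-1$ until it is at least $1$. Then $u\in H^{\alpha/2}$ and $(H_0+U)u=u$. Our hypotheses give $u=0$, so $f_n\rightharpoonup0$.

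Let $\phi$ be smooth, equal to $0$ for $|\xi|\le2$ and to $1$ for $|\xi|\ge3$. Put $u_n=\phi(D)H_0^{-1}f_n$, which is weakly null in $H^{\alpha-\mu/2}$. For $\frac12<\sigma_1<\frac\mu2$, the operator $R_0(1)-\phi(D)H_0^{-1}$ maps $X$ boundedly into $H^{2\alpha-\mu/2,-\sigma_1}$, hence compactly into $X^*$. Therefore
$$f_n+U_nu_n\to0\quad\text{in }X.$$
We obtain a contradiction once $u_n\to0$ in $X^*$.

In case C this follows from compactness of the embedding. In case A, $U_nu_n$ is bounded in $H^{-\alpha/2,\alpha}$ and weakly null, so $(1-\phi(D))f_n\to0$ in $X$. Thus
$$(H_0+U_n)u_n=\phi(D)f_n+U_nu_n\to0\quad\text{in }X\subset\dot H^{-\alpha/2}.$$
The second inequality of (R1) is invariant under $G$, so $u_n\to0$ in $\dot H^{\alpha/2}\subset X^*$. This proves (2.2).

By (F1), (2.2) persists for $1+V_gR_0(z)$, $z\in\mathcal Z$, if $c_0$ is small. For $\operatorname{Im}z>0$ this operator has the inverse $1-V_gR_g(z)$. By the method of continuity it is invertible on all of $\mathcal Z$, with uniformly bounded inverse. All assertions follow from $R_g=R_0(1+V_gR_0)^{-1}$.

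*Proof in case B.* Here $V_g=V$. Choose $s\in(\frac12,\frac\alpha2)$ with $s'=\alpha-s<d/2$, and put $\sigma=\min(s,1)$. Frank's inequality [F, Theorem 1.2], valid for $0<s<\alpha/2<d/2$, states that

$$\||D|^su\|_2^2\lesssim\langle Hu,u\rangle^{2s/\alpha}\|u\|_2^{2-4s/\alpha}. \tag{2.3}$$

Hence $\ker H=0$, and the form domain lies between $H^{s'}$ and $H^s$. So $R(z):H^{-s}\to H^s$, and (2.1) holds off the spectrum.

The symbol $\langle\xi\rangle^\alpha/(|\xi|^\alpha+1)$ is bounded and Lipschitz, so $R_0(-1)$ maps $H^{-s',\sigma}$ to $H^{s,\sigma}$. By (2.1) and (F3), $J=R(-1)$ maps $H^{-s,\sigma}$ to $H^{s,\sigma}$. Let $A$ be the generator of dilations. Interpolating $H^{1,1}\subset D(A)$ with $L^2$ gives $H^{s,\sigma}\subset D(|A|^\sigma)$.

By homogeneity and the Stone–von Neumann theorem, $(H,A)$ is unitarily equivalent to $(e^t,\pm i\alpha\partial_t)$ on a vector-valued $L^2(\mathbb R)$. There, elements of $D(|A|^\sigma)$ are Hölder continuous. By Privalov's theorem, $\langle A\rangle^{-\sigma}R(z)\langle A\rangle^{-\sigma}$ extends norm continuously to $\mathcal Z$. Now use
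$$R(z)=J+(z+1)J^2+(z+1)^2JR(z)J.\qquad\blacksquare$$

### The stationary formula

Factor $V=(\langle x\rangle^{-\sigma}\langle D\rangle^s)^*(\langle x\rangle^\sigma\langle D\rangle^{-s}V)$. By Proposition 5, (F1) and (F3), these factors are relatively bounded and locally Kato smooth for $H$ and $H_0$ respectively, at energies $\lambda^\alpha$ with $\lambda\in I$. The Kato–Lavine theorem [RS, Theorems XIII.30–31] shows that the wave operators exist at these energies and map the spectral subspaces of $H_0$ onto those of $H$. This gives (1.1) in cases A and B.

Define $E$ on $\mathfrak h$ by $\widehat{Eh}=h\,d\theta$. It maps into $H^{r,-\sigma}$ for every $r$. Set

$$\Psi_g=(1-R_g(1)V_g)E:\mathfrak h\to H^{s,-\sigma},\qquad T_g=V_g\Psi_g:\mathfrak h\to H^{-s',\sigma}.$$

Both families are tame, and (2.1) gives

$$\Psi_g=E-R_0(1)T_g . \tag{2.4}$$

Let $\mathcal D=\{f:\hat f\in C_c^\infty(\mathbb R^d\setminus0)\}$. For $f\in\mathcal D$ write $f=\int f_\lambda\,d\lambda$, with $\hat f_\lambda$ carried by the sphere of radius $\lambda$. The Abel means of $e^{-itH}e^{itH_0}\chi(|D|)f$ are
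$$\int\chi(\lambda)\big(1-R(\lambda^\alpha+i\eta)V\big)f_\lambda\,d\lambda.$$
Let $\eta\downarrow0$ and change variables. For $f,F\in\mathcal D$, any fixed $O$, and $g=\lambda O$, we get

$$\langle Wf,F\rangle=\int_0^\infty\chi(\lambda)\,\big\langle\mathcal F\Psi_g[\hat f(g\,\cdot)|_S],\ \hat F(g\,\cdot)\big\rangle\,\lambda^{d-1}d\lambda . \tag{2.5}$$

## 3. The potential as an operator between spheres

Fix $1<p<\infty$ and $0<\epsilon<\min(\frac{\mu-1}3,\sigma-\frac12,\frac12)$. For a bounded continuous family $b=(b_\lambda)_{\lambda>0}$ in $B(\mathfrak h)$, define $\operatorname{Op}(b)$ by

$$\widehat{\operatorname{Op}(b)f}(\lambda\,\cdot)=b_\lambda[\hat f(\lambda\,\cdot)]\quad\text{on }S .$$

The families with $\sup_\lambda\|b_\lambda\|+\|\operatorname{Op}(b)\|_{p\to p}<\infty$ form a Banach algebra $\mathcal A$.

**Lemma 6.** *If the integer $m$ is large in terms of $d$, then*
$$\|b\|_{\mathcal A}\lesssim\max_{j\le m}\sup_\lambda\|(\lambda\partial_\lambda)^jb_\lambda\|_{\mathfrak h^{-m}\to\mathfrak h^m}.$$

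*Proof.* Let $(Y_i)$ be a real orthonormal basis of spherical harmonics, and let $b_{ij}(\lambda)=\langle b_\lambda Y_j,Y_i\rangle$. Let $\Pi$ be averaging over rotations. It is a contraction on $L^p$ and commutes with the Fourier transform. Then
$$\operatorname{Op}(b)=|S|\sum_{i,j}b_{ij}(|D|)\,Y_i(D/|D|)\,\Pi\,Y_j(D/|D|).$$
The Mikhlin norm of $Y_i(\xi/|\xi|)$ and the number of harmonics grow polynomially in the degree. The Mikhlin norm of $b_{ij}(|\xi|)$ is $O(\langle\deg Y_i\rangle^{-m}\langle\deg Y_j\rangle^{-m})$. So the series converges absolutely in operator norm. ∎

Let $(U_\lambda)_{\lambda>0}$ be tame in $\mathcal V^\mu$. For $\rho,\tau>0$ define $v(\rho,\tau)=(v_\lambda(\rho,\tau))_\lambda$ by

$$v_\lambda(\rho,\tau)h(\theta)=(2\pi)^{-d/2}\int_S\hat U_\lambda(\rho\theta-\tau\theta')h(\theta')\,d\theta' .$$

**Lemma 7.** *Let $\|\cdot\|$ be the norm of $\mathcal A$, or $\sup_\lambda\|\cdot\|_{\mathfrak h^m\to\mathfrak h^{m+\epsilon}}$ for any $m\in\mathbb R$. Then*
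$$\|v(\rho,\tau)\|\lesssim(\rho+\tau)^{\mu-d}.$$
*If $\frac14\le\frac{\rho'+\tau'}{\rho+\tau}\le4$, then*
$$\|v(\rho,\tau)-v(\rho',\tau')\|\lesssim(\rho+\tau)^{\mu-d-2\epsilon}\big(|\rho-\rho'|+|\tau-\tau'|\big)^{2\epsilon}.$$
*The constants involve finitely many seminorms of the family $U_\lambda$.*

*Proof.* Since $0<\mu<d$, $\hat U_\lambda$ is a function with $|\partial^\beta\hat U_\lambda(\xi)|\lesssim|\xi|^{\mu-d-|\beta|}$. The same holds for its derivatives in $\log\lambda$. These bounds are scale invariant, so we may work in the convex region $1\le\rho+\tau\le4$.

Decompose dyadically:
$$(2\pi)^{-d/2}\hat U_\lambda(\xi)=\sum_{\eta\in2^{\mathbb Z}}\eta^{\mu-d}u_{\lambda,\eta}(\xi/\eta).$$
Here $u_{\lambda,\eta}$ is supported in $\frac12\le|\xi|\le2$, and all its derivatives in $(\xi,\log\lambda)$ are bounded uniformly in $\eta$. Let $v^\eta$ be the corresponding piece of $v$. Only $\eta\le8$ contributes. We have
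$$|\rho\theta-\tau\theta'|^2=(\rho-\tau)^2+\rho\tau|\theta-\theta'|^2\ge\tfrac14(\rho+\tau)^2|\theta-\theta'|^2 .$$
So the kernel of $v^\eta$ vanishes unless $|\rho-\tau|\le2\eta$ and $|\theta-\theta'|\le4\eta$.

*Claim.* For smooth $c$, the operator with kernel $c(\theta,\theta')u_{\lambda,\eta}((\rho\theta-\tau\theta')/\eta)$ has norm $O(\eta^{d-1})$ in $\mathcal A$ and on each $\mathfrak h^m$.

For $\eta$ bounded below this follows from Lemma 6. For small $\eta$, use a partition of unity to restrict $\theta$ to a small cap. Choose skew-symmetric matrices $L_1,\dots,L_{d-1}$ such that the vectors $L_i\theta$ form a basis of $T_\theta S$ on the closed cap. Put $O_y=\exp(\sum y_iL_i)$. Uniformly in $\theta$, the map $y\mapsto O_y\theta$ is a diffeomorphism near $0$, with smooth Jacobian $\mathcal J(\theta,y)$ and $|O_y\theta-\theta|\approx|y|$.

After substituting $\theta'=O_{\eta y}\theta$, the operator becomes
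$$h\mapsto\eta^{d-1}\int_{|y|\le C}n_y(\lambda\theta)\,h(O_{\eta y}\theta)\,dy,$$
where
$$n_y(\lambda\theta)=c(\theta,O_{\eta y}\theta)\,\mathcal J(\theta,\eta y)\,u_{\lambda,\eta}\Big(\frac{\rho-\tau O_{\eta y}}{\eta}\,\theta\Big).$$
The matrix $(\rho-\tau O_{\eta y})/\eta$ is bounded, because $|\rho-\tau|\le2\eta$ and $\|O_{\eta y}-1\|\lesssim\eta$. Hence all derivatives of $n_y$ in $(\log\lambda,\theta)$ are uniformly bounded.

For each $y$, the integrand therefore acts on $\mathbb R^d$ as a rotation followed by the Mikhlin multiplier $n_y(D)$. It is also uniformly bounded on $\mathfrak h^m$. This proves the claim.

Applying $\partial_\rho$, $\partial_\tau$, or a rotation vector field in $\theta$ produces $\eta^{-1}$ times a sum of kernels of the same form. Interpolating between the target spaces $\mathfrak h^m$ and $\mathfrak h^{m+1}$, we get in each norm of the lemma
$$\|v^\eta\|+\eta\|\nabla_{\rho,\tau}v^\eta\|\lesssim\eta^{\mu-1-\epsilon}.$$
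The $C^{2\epsilon}$ norm of $v^\eta$ in $(\rho,\tau)$ is thus $O(\eta^{\mu-1-3\epsilon})$, which is summable. ∎

## 4. The $T$-matrix

Let $w_{a,b}(\rho)=\rho^a$ for $\rho\le1$ and $w_{a,b}(\rho)=\rho^b$ for $\rho\ge1$. For a Banach space $B$, let $Y^{a,b}(B)$ be the space of functions $f:(0,\infty)\to B$ with norm

$$\|w_{a,b}f\|_{L^2(d\rho/\rho;B)}+\|f\|_{C^\epsilon([1/2,2];B)} .$$

Define

$$Kf(\rho)=\int_0^\infty\frac{v(\rho,\tau)f(\tau)}{\tau^\alpha-1-i0}\,\tau^{d-1}d\tau . \tag{4.1}$$

**Lemma 8.** *Let $(B,B')=(\mathcal A,\mathcal A)$, or fix $\lambda$ and let $(B,B')=(\mathfrak h^m,\mathfrak h^{m+\epsilon})$. If $a',b\in(0,d-\mu)$ and $a\le a'+\mu$, then*
$$\|Kf\|_{Y^{a',b}(B')}+\sup_\rho w_{a',b}(\rho)\|Kf(\rho)\|_{B'}\lesssim\|f\|_{Y^{a,b}(B)} .$$

*Proof.* For $\tau\notin[\frac12,2]$ we have $|\tau^\alpha-1|\gtrsim\langle\tau\rangle^\mu$. With the weights included, this part of $K$ has a kernel, relative to $d\tau/\tau$, bounded by a constant times
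$$\frac{w_{a',b}(\rho)\,\tau^d}{w_{a,b}(\tau)\langle\tau\rangle^\mu(\rho+\tau)^{d-\mu}}\lesssim\frac{w_{a',b}(\rho)}{w_{a',b}(\tau)}\Big(\frac\tau{\rho+\tau}\Big)^{d-\mu}\lesssim\min\Big(\frac\rho\tau,\frac\tau\rho\Big)^c$$
for some $c>0$. Young's inequality gives the $L^2$ bound, and Cauchy–Schwarz gives the pointwise bound. The Hölder bound follows in the same way from the second estimate of Lemma 7.

On $[\frac12,2]$, integration against $(\tau^\alpha-1-i0)^{-1}$ is bounded on $C^\epsilon$. Lemma 7 gives $\|v(\rho,\cdot)\|_{C^\epsilon[1/2,2]}\lesssim\langle\rho\rangle^{\mu-d}$. For $\rho,\rho'\in[\frac12,2]$ it also gives
$$\|v(\rho,\cdot)-v(\rho',\cdot)\|_{C^\epsilon[1/2,2]}\lesssim|\rho-\rho'|^\epsilon,$$
since a mixed second difference is $O(\min(|\rho-\rho'|,|\tau-\tau'|)^{2\epsilon})$. These two bounds handle the remaining part. ∎

Identify a distribution $f$ on $\mathbb R^d$ with $\rho\mapsto\hat f(\rho\,\cdot)|_S$. Plancherel's theorem and the trace theorem give the first statement below, and the second follows from it by duality:

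$$H^{-r,\sigma}\subset Y^{d/2,\,d/2-r}(\mathfrak h),\qquad R_0(1):Y^{d/2,\,d/2-r}(\mathfrak h)\to H^{\alpha-r,-\sigma}. \tag{4.2}$$

For $r\in\{s,s'\}$ we have $d/2-r\in(0,d-\mu)$. On these spaces, $K_\lambda=V_\lambda R_0(1)$ is the operator (4.1) with $U_\lambda=V_\lambda$. Indeed, with $i\eta$ in place of $i0$ this is the convolution theorem in polar coordinates, and both sides converge as $\eta\downarrow0$.

Define $t(\rho)=(t_\lambda(\rho))_\lambda$ by
$$t_\lambda(\rho)h=\chi(\lambda)\,\widehat{T_\lambda h}(\rho\,\cdot)|_S .$$

**Proposition 9.** *For every $a>0$,*
$$\|t(\rho)\|_{\mathcal A}\lesssim\rho^{-a}\quad(0<\rho\le64),\qquad\|t(\rho)-t(1)\|_{\mathcal A}\lesssim|\rho-1|^\epsilon\quad(\tfrac12\le\rho\le2).$$

*Proof.* We may take $a$ small. The family
$$M_\lambda=1-V_\lambda R_\lambda(1):H^{-s,\sigma}\to H^{-s',\sigma}$$
is tame. By (2.1), $M_\lambda=1-K_\lambda M_\lambda=1-M_\lambda K_\lambda$. Therefore
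$$T_\lambda=M_\lambda V_\lambda E=\sum_{n<2N}(-K_\lambda)^nV_\lambda E+K_\lambda^NM_\lambda K_\lambda^NV_\lambda E .$$

*The Born terms.* Take $U_\lambda=\tilde\chi(\lambda)V_\lambda$, where $\tilde\chi$ is smooth, supported in $I$, and equal to $1$ on $\operatorname{supp}\chi$ and near $\infty$. Then $U_\lambda E$ corresponds to $v(\cdot,1)$. By Lemma 7, this function satisfies the asserted bounds and lies in $Y^{a,b}(\mathcal A)$ for $0<b<d-\mu$. Lemma 8 with $B=\mathcal A$ handles each further term.

*The remainder.* Take $m$ from Lemma 6 and $N\ge\max(m/\epsilon,d)$. By Lemmas 7 and 8, (4.2) and (F3), the following maps are bounded:
$$\mathfrak h^{-m}\xrightarrow{K_\lambda^{N-1}V_\lambda E}Y^{d/2,\,d/2-s}(\mathfrak h)\xrightarrow{K_\lambda}H^{-s,\sigma}\xrightarrow{M_\lambda}Y^{d/2,\,d/2-s'}(\mathfrak h)\xrightarrow{K_\lambda^N}Y^{a,\,d/2-s'}(\mathfrak h^m).$$
In the last arrow, each factor gains $\epsilon$ angular derivatives and lowers the first index by up to $\mu$.

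Every factor other than $M_\lambda$ depends linearly and continuously on $V_\lambda\in\mathcal V^\mu$. So all factors are tame, and the pointwise and Hölder bounds of Lemma 8 hold for every $\log\lambda$-derivative of the remainder, as an operator $\mathfrak h^{-m}\to\mathfrak h^m$. Apply Lemma 6 to its value at $\rho$, and to the difference of its values at $\rho$ and $1$. ∎

## 5. The $L^p$ bound

**Proposition 10.** *Suppose (1.2) holds for some $q\in[2,\infty)$, with the supremum taken over $\lambda\in I$. Then $W$ is bounded on $L^p$ for $1<p<q$.*

*Proof.* Let $\varphi$ be smooth and radial, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put $\varphi_{\le j}=\varphi(2^{-j}\cdot)$ and $\varphi_j=\varphi_{\le j}-\varphi_{\le j-1}$, with corresponding multipliers $P_{\le j}$ and $P_j$. Split
$$W=\sum_jP_{\le j+4}WP_j+\sum_{k\ge j+5}P_kWP_j=:W^{\rm lo}+W^{\rm hi}.$$
The sums are finite when tested on $\mathcal D$, which is dense in $L^p$ and $L^{p'}$.

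**Step 1: $W^{\rm lo}$ is bounded for every $1<p<\infty$.** Let $D_\rho f(x)=\rho^df(\rho x)$, so that $\|D_\rho\|_{p\to p}=\rho^{d/p'}$. Inserting (2.4) into (2.5) gives, weakly on $\mathcal D$,

$$W^{\rm lo}=\chi(|D|)-\int_0^\infty\frac{D_\rho\operatorname{Op}(t(\rho))\,\omega_\rho(D)}{\rho^\alpha-1-i0}\,\frac{d\rho}\rho,\qquad\omega_\rho(\xi)=\sum_j\varphi_{\le j+4}(\rho\xi)\varphi_j(\xi).$$

The $\omega_\rho$ are Mikhlin multipliers uniformly in $\rho$. They equal $1$ for $\rho\le8$ and vanish for $\rho\ge64$.

By Proposition 9 with $a<d/p'$, the integral over $\rho\notin[\frac12,2]$ converges absolutely in operator norm. So does the integral over $[\frac12,2]$ with $t(\rho)$ replaced by $t(\rho)-t(1)$. What remains is
$$\Big(\int_{1/2}^2\frac{D_\rho}{\rho^\alpha-1-i0}\frac{d\rho}\rho\Big)\operatorname{Op}(t(1)).$$
Use the isometry $f\mapsto e^{yd/p}f(e^y\theta)$ onto $L^p(\mathbb R\times S)$. The first factor becomes a linear combination of the identity, a truncated Hilbert transform in $y$, and a convolution in $y$ with an integrable function. It is bounded by M. Riesz's theorem.

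**Step 2: the high frequencies of $\Psi_gh$ concentrate at the origin.** Let $\Lambda\ge32$, $\|h\|_{\mathfrak h}=1$ and $\psi_g=\Lambda^{-d}(\Psi_gh)(\cdot/\Lambda)$. All bounds in this step are uniform in $\Lambda$ and $h$.

Dilation by $\Lambda$ has norm $O(\Lambda^{d/2})$ on $H^{s,-\sigma}$, so $\psi_g$ is tame in that space. By (2.4),
$$(|\xi|^\alpha-\Lambda^{-\alpha})\hat\psi_g=-\widehat{V_{\Lambda g}\psi_g}\quad\text{for }|\xi|>1/\Lambda .$$

We claim that $\zeta(D)\psi_g$ is tame in $H^{0,m}$ for every $m$ and every $\zeta\in C_c^\infty(\{|\xi|>\frac18\})$. This holds for $m=-\sigma$. Assume it for some $m$ and all $\zeta$. Choose a cutoff $\tilde\zeta$ of the same kind, equal to $1$ near $\operatorname{supp}\zeta$, and put $\zeta_1=\zeta/(|\xi|^\alpha-\Lambda^{-\alpha})$. Then
$$\zeta(D)\psi_g=-\zeta_1(D)V_{\Lambda g}\tilde\zeta(D)\psi_g-\zeta_1(D)V_{\Lambda g}(1-\tilde\zeta(D))\psi_g .$$

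The first term is tame in $H^{0,m+\mu}$ by (F3). The operator in the second term has a Fourier kernel proportional to
$$\zeta_1(\xi)\hat V_{\Lambda g}(\xi-\xi')(1-\tilde\zeta(\xi')).$$
This kernel is smooth and compactly supported in $\xi$, and all its derivatives in $(\xi,\xi',g)$ are $O(\langle\xi'\rangle^{\mu-d})$. Since $s'<d/2$, the function $\langle\xi'\rangle^{\mu-d-s}$ lies in $L^2$. So this operator is tame from $H^{s,-\sigma}$ to every $H^{0,m'}$. The claim follows by induction.

**Step 3: kernel bounds.** Let $Z_{kj}(x,y)$ be the kernel of $P_kWP_j$, for $k\ge j+5$. We show that for every $\gamma>d/q$ and every $m$,

$$|Z_{kj}(x,y)|\lesssim2^{jd}\,2^{(k-j)\gamma}\langle2^kx\rangle^{-m}\langle2^jy\rangle^{-m}. \tag{5.1}$$

Replacing $V,I,\chi$ by $V_{2^j},2^{-j}I,\chi(2^j\cdot)$ changes none of our constants. So assume $j=0$ and put $\Lambda=2^k$. We may suppose $WP_0\ne0$, so that $2\in I$. By intertwining and (1.2),

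$$|Z_{k0}|\le\|P_k\|_{q\to\infty}\,\|1_{(0,2^\alpha]}(H)\|_{2\to q}\,\|WP_0\|_{1\to2}\lesssim\Lambda^{d/q}. \tag{5.2}$$

For a second bound, let $\hat F(\xi)=\varphi_k(\xi)e^{-ix\cdot\xi}$. Then $\overline{Z_{k0}(x,\cdot)}$ is a constant multiple of $P_0W^*F$. By (2.5), for $\frac12\le|g|\le2$,
$$\big\langle h,\widehat{W^*F}(g\,\cdot)\big\rangle_{\mathfrak h}=\chi(|g|)\,\Lambda^d\int\hat\psi_g(\xi)\,\varphi_0(g\xi)\,e^{i\Lambda x\cdot g\xi}\,d\xi .$$

The integrand is supported in $\frac14\le|\xi|\le4$. By Step 2 and integration by parts, every $g$-derivative of the right side is $O(\Lambda^d\langle\Lambda x\rangle^{-m})$. The generators of $G$ span the tangent space at each point of $\mathbb R^d\setminus0$. Hence every Sobolev norm of $\varphi_0\widehat{W^*F}$ obeys the same bound. Thus, for every $m$,

$$|Z_{k0}(x,y)|\lesssim_m\Lambda^d\langle\Lambda x\rangle^{-m}\langle y\rangle^{-m}. \tag{5.3}$$

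A geometric mean of (5.2) and (5.3), with small weight on (5.3), gives (5.1).

**Step 4: summation.** Choose $d/q<\gamma<d/p$ and $m=2d$. Summing first in $k$ and then in $j$,
$$\sum_{k\ge j+5}|Z_{kj}(x,y)|\lesssim|x|^{-\gamma}\sum_j2^{j(d-\gamma)}\langle2^jx\rangle^{-d}\langle2^jy\rangle^{-d}\lesssim\frac1{|x|^\gamma(|x|+|y|)^{d-\gamma}} .$$
This kernel is rotation invariant and homogeneous of degree $-d$, and
$$\int(1+|y|)^{\gamma-d}|y|^{-d/p}dy<\infty.$$
By Schur's test it is bounded on $L^p$. ∎

## 6. Proofs of the main results

We use the following case of the Stein–Weiss inequality [SW]:

$$|D|^{-\mu}|x|^{-\mu}\ \text{ is bounded on }L^q\text{ for }\frac d{d-\mu}<q<\infty . \tag{6.1}$$

**Proof of Theorem 1.** Existence and (1.1) were shown in Section 2. Boundedness for $p<p_H$ is Proposition 10.

Conversely, suppose $W_\pm$ is bounded on $L^p$ with $2\le p<\infty$. By (1.1) and the free Bernstein inequality,
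$$\|1_{(0,\lambda^\alpha]}(H)\|_{2\to p}\lesssim\lambda^{d/2-d/p}.$$
After rescaling this is (1.2), so $p\le p_H$. ∎

**Proof of Theorem 3.** By Proposition 10 it suffices to prove (1.2), over $\lambda\ge\lambda_0$, for all finite $q\geq2$.

The $V_\lambda$ are uniformly infinitesimally form bounded. So Sobolev's inequality gives (1.2) for $q=2d/(d-\mu)$. For $u$ in the range of $1_{(0,1]}(H_\lambda)$, write
$$u=R_0(-1)(H_\lambda+1)u-\big(R_0(-1)|D|^\mu\big)|D|^{-\mu}V_\lambda u .$$
The vector $(H_\lambda+1)u$ lies in the same range. By (6.1) and Sobolev embedding, (1.2) for $q$ implies (1.2) for every finite $\tilde q$ with $0\le1/q-1/\tilde q\le(\alpha-\mu)/d$. Iterate. ∎

**Proof of Corollary 2(a).** Condition (R1) follows from $H\ge cH_0$.

For (R2), let $(H_0+U)u=u$ with $u\in H^{\alpha/2}$. Suppose first that $\alpha=2$. Since $U=o(1/|x|)$, Kato's theorem [K] shows that $u$ vanishes near infinity. Unique continuation in $\mathbb R^d\setminus0$ gives $u=0$. This argument does not use (R1), and it also applies in Theorem 3.

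In general, $u_\lambda=u(\cdot/\lambda)$ solves $(\lambda^\alpha H_0+U(\cdot/\lambda))u_\lambda=u_\lambda$. Pair this with $u$, subtract the equation for $u$ paired with $u_\lambda$, divide by $\lambda-1$, and let $\lambda\to1$. This gives the virial identity
$$\langle(\alpha H_0-x\cdot\nabla U)u,u\rangle=0 .$$
If $V$ is homogeneous, the left side equals $\alpha\|u\|_2^2$. If $x\cdot\nabla V\le0$, it is at least $\alpha\langle H_0u,u\rangle$. In both cases $u=0$.

Sobolev's inequality gives $\sup_\lambda\|e^{-H_\lambda}\|_{2\to r}<\infty$ for $r=2d/(d-\alpha)$, so $p_H\ge r$. By Theorem 1, $e^{-tH}$ is uniformly bounded on $L^p$ for $2\le p<p_H$.

Conversely, suppose it is uniformly bounded on $L^q$ with $q>r$. Interpolate this with the $L^2\to L^r$ bound and iterate. We get
$$\sup_\lambda\|e^{-nH_\lambda}\|_{2\to q_n}<\infty\quad\text{with }q_n\uparrow q.$$
This implies (1.2) for each $q_n$, so $p_H\ge q$.

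Finally, if $\alpha\le2$ and $V\ge0$, the semigroup is dominated by $e^{-tH_0}$, so $p_H=\infty$. ∎

**Proof of Corollary 2(b).** Put $B_\lambda=H_0^{-1}V_\lambda$. Approximate $V$ by functions in $C_c^\infty(\mathbb R^d\setminus0)$ in the norm $\sup|x|^\alpha|\cdot|$. By Hardy's inequality and (6.1), $B_\lambda$ is compact on $\dot H^{\alpha/2}$ and on $L^q$ for $d/(d-\alpha)<q<\infty$.

Compactness and the Fredholm alternative give (R1). The closure in (R2) is $\{V_\lambda\}\cup\{0\}$, so (R2) holds too.

The operator $1+B_\lambda$ is injective, hence invertible, on $\dot H^{\alpha/2}\cap L^q$. On $L^q$ it therefore has dense range and is invertible. By scaling, the norm of the inverse is independent of $\lambda$.

Suppose (1.2) holds with exponent $r\ge2$; it does for $r=2$. Let $q>r$ be finite, with $q\ge2d/(d-\alpha)$ and $1/r-1/q\le\alpha/d$. For $u$ in the range of $1_{(0,1]}(H_\lambda)$,
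$$(1+B_\lambda)u=P_{\le0}(1+B_\lambda)u+(1-P_{\le0})H_0^{-1}H_\lambda u .$$
The right side lies in $\dot H^{\alpha/2}\cap L^q$, so $u\in L^q$. For $\max(2,\frac d{d-\alpha})<r_1<q$ we obtain
$$\|u\|_q\lesssim\|u\|_{r_1}+\|H_\lambda u\|_r\lesssim\|u\|_{r_1}+\|u\|_2 .$$
Interpolating $\|u\|_{r_1}$ between $\|u\|_2$ and $\|u\|_q$ gives (1.2) for $q$. By iteration, $p_H=\infty$. ∎

**Proof of Corollary 2(c).** The semigroup $e^{-tH}$ is the Feynman–Kac semigroup of [BJLP]; see [BGJP, Theorem 5.4].

For $\kappa_\delta<\kappa_*$, part (a) applies. For $\kappa_\delta=\kappa_*$, the same proof identifies $p_H$ with the semigroup exponent, since (2.3) supplies an $L^2\to L^r$ bound for some $r>2$. By [BJLP, Theorem 4] and scaling, $p_H=d/\delta$.

Suppose $W_\pm$ were bounded on $L^p$ with $p\delta\ge d$. It is also bounded on $L^{p'}$, so (1.1) would make $e^{-tH}$ bounded on $L^p$. This contradicts [BJLP, Theorem 4].

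If $\delta<d/p^*$, then $W_\pm$ and $W_\pm^*$ are both bounded on $L^p$. They are mutually inverse because $H\ge0$ and $\ker H=0$. ∎

**Proof of Proposition 4.** The wave operators exist by Cook's method. Suppose $W_\pm$ is bounded on $L^p$ for some $p<2$. The corresponding wave operators $W_\lambda$ of $H_\lambda$ have the same $L^p$ norm.

Fix a radial Schwartz function $f$ with $\|f\|_2=1$, and put $u_\lambda=W_\lambda f$. Then $u_\lambda$ is radial, $\|u_\lambda\|_2=1$, $\|u_\lambda\|_p\lesssim1$, and
$$\||D|^{\alpha/2}u_\lambda\|_2^2+\int V_\lambda|u_\lambda|^2=\langle H_0f,f\rangle .$$

As $\lambda\to0$, $V_\lambda\to\infty$ locally uniformly on $\mathbb R^d\setminus0$. Hence $u_\lambda\rightharpoonup0$ in $H^{\alpha/2}$. Radial $H^{\alpha/2}$ embeds compactly in $L^q$ for $2<q<2d/(d-\alpha)$ [L], so $\|u_\lambda\|_q\to0$. Hölder's inequality between $L^p$ and $L^q$ now gives $\|u_\lambda\|_2\to0$, a contradiction. ∎
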